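\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tv}{\mathrm{TV}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
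\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Inf}{Inf}

\begin{document}
\title[Cutoff up to the critical window]{Cutoff for the planar stochastic Ising model\\ up to the critical window}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Glauber dynamics for the Ising model on $(\Z/n\Z)^2$ is known to have cutoff at each fixed $\beta<\beta_c$. We determine how far this persists when $\beta$ approaches $\beta_c$ with $n$. Uniformly in $n$ and in $\beta\le\beta_c$, the mixing time equals the relaxation time multiplied by $\log k+O(\sqrt{\log k})$, where $k=2+n(\beta_c-\beta)$. Thus cutoff occurs exactly when $n(\beta_c-\beta)\to\infty$, and it is equivalent to Peres's product condition.

We also show that the log-Sobolev constant has the same order as the spectral gap, uniformly up to and including the critical point. The proofs do not need the value of the dynamical critical exponent.
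\end{abstract}
\maketitle

\section{Introduction}

Lubetzky and Sly \cite{LS13,LS16} proved that Glauber dynamics for the Ising model on a lattice torus reaches equilibrium abruptly at every fixed temperature above the critical one. At such a temperature the correlation length and the relaxation time are bounded, and their information percolation method \cite{LS16} works with space-time blocks of bounded size. Both scales diverge at the critical point. In the plane, the exponent that relates them is not known.

We address two questions about this regime.

\smallskip
(i) \emph{Where does cutoff end?} If the side length $n$ is much larger than the correlation length $\xi\asymp1/(\beta_c-\beta)$, the torus should behave like $(n/\xi)^2$ independent critical systems. This suggests cutoff at time $\trel\log(n/\xi)$ as soon as $n/\xi\to\infty$, however slowly, and no cutoff otherwise. It would follow that cutoff is equivalent to the \emph{product condition} $\tmix/\trel\to\infty$. Peres proposed this criterion in 2004. It fails for general chains but is expected to hold for natural ones (see \cite{LP,PS}).

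Earlier work: the corresponding picture on the complete graph was established by Ding, Lubetzky and Peres \cite{DLP}, following \cite{LLP}. On lattices, the estimates of \cite{LS13,LS16} are for fixed $\beta$. The extensions to general graphs \cite{LS17} and to the Potts model \cite{SY} require a sufficiently high temperature. The general criterion of Pedrotti and Salez \cite{PS} requires a Poincar\'e inequality for the law of the chain out of equilibrium, which they obtain from positive curvature.

\smallskip
(ii) \emph{Is there a single time scale near criticality?} Dynamic scaling predicts that a box of side $\xi$ forgets any initial state within a bounded number of relaxation times. One then expects the inverse spectral gap and the inverse log-Sobolev constant to have the same order.

Earlier work: at $\beta_c$ in the plane, both lie between two different powers of $n$ \cite{LS12}. Bauerschmidt and Dagallier \cite{BaD} bound the log-Sobolev constant in terms of the susceptibility, which gives polynomial bounds in dimensions $d\ge5$. We know of no comparison of the two constants that is uniform near $\beta_c$.

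\subsection{Results}
We consider heat-bath dynamics, with rate one at each site, for the zero-field Ising measure $\pi$ on $\T_n=(\Z/n\Z)^2$. Here $\beta_c=\frac12\log(1+\sqrt2)$, and $\trel$ is the inverse spectral gap. We write $\tmix(\eps)$ for the worst-case total-variation mixing time and $\tmix^{(+)}(\eps)$ for the mixing time from the all-plus state.

\begin{maintheorem}\label{thm:cutoff}
For every $0<\eps<1$ there is $C_\eps$ such that for all $n\ge3$ and all $0\le\beta\le\beta_c$,
\begin{equation}\label{eq:main}
\Big|\frac{\tmix(\eps)}{\trel}-\log k\Big|\le C_\eps\sqrt{\log k}\,,\qquad\text{where } k=2+n(\beta_c-\beta)\,.
\end{equation}
The same holds for $\tmix^{(+)}(\eps)$. Consequently, for any sequence $\beta_n\in[0,\beta_c]$ the following are equivalent:
\begin{enumerate}
\item the dynamics has cutoff;
\item $\tmix(\frac14)/\trel\to\infty$;
\item $n(\beta_c-\beta_n)\to\infty$.
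\end{enumerate}
\end{maintheorem}

For example, at $\beta=\beta_c-n^{-a}$ with $0<a<1$ there is cutoff at time $(1-a)\,\trel\log n$, while $\tmix(\frac14)\asymp\trel$ throughout the window $0\le\beta_c-\beta=O(1/n)$. The second theorem answers question (ii). In it, $\cE$ is the Dirichlet form of the dynamics.

\begin{maintheorem}\label{thm:lsi}
There is an absolute constant $C$ such that for all $n\ge3$, all $0\le\beta\le\beta_c$ and all $f$,
\[\Ent_\pi(f^2)\le C\,\trel\,\cE(f)\,.\]
\end{maintheorem}

The best constant in this inequality is at least $2\trel$ for every reversible chain, so the order is optimal.

\begin{remark*}
For fixed $\beta<\beta_c$ the window in \eqref{eq:main} is larger than the $O(1)$ window of \cite{LS16}. We expect the true window to be $O(\trel)$ throughout, but we do not prove this. We do not treat $\beta>\beta_c$ or higher dimensions.
\end{remark*}

\subsection{Methods: measuring damage by increasing functions}
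Information percolation relies on exact coalescence of the monotone coupling in most space-time blocks. We have no such estimate for blocks of side $\xi$ and height $\trel$. We also have no a priori bound of order $\xi$ on the distance that information travels in time $\trel$. We therefore measure the discrepancy between two ordered configurations by bounded increasing functions of $\xi$-boxes.

\subsubsection*{Below the correlation length}
We prove that a box of side $r\le\xi$ relaxes in time $O((r/\xi)^{7/4}\trel)$. The starting point is that the resolvent of the dynamics in a box with \emph{plus} boundary turns an increasing function into a local function whose Dirichlet form is small \emph{on the torus}. With this, any obstruction to relaxation at scale $r$ can be converted into a slowly varying increasing local function. Such a function feels a distant boundary, so the sum of its translates is slower still at a larger scale. Summing over scales gives Theorem~\ref{thm:lsi}.

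\subsubsection*{Above the correlation length}
Let $K\asymp n/\xi$. Slightly after time $\trel\log K$, the total discrepancy between the extreme chains is $o(K)$. In equilibrium, an influence crosses a distance $K\xi$ with probability $e^{-cK}$. Since the dimension is two, the second quantity wins, and a downward induction on scales shows that the dynamics is local from then on. Correlations created earlier remain uncontrolled. We handle them with a variant of the Miller--Peres lemma \cite{MP}, used in \cite{LS16}, which allows the damage to depend on the whole configuration.

\subsection{Organization}
Section~\ref{sec:frame} contains notation and equilibrium estimates. Section~\ref{sec:key} states the three main dynamical estimates and deduces Theorem~\ref{thm:lsi} from the first of them. Section~\ref{sec:cutoff} proves Theorem~\ref{thm:cutoff} modulo these estimates, whose proofs occupy \S\ref{sec:below} and \S\ref{sec:above}.

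\section{Framework}\label{sec:frame}

\subsection{Preliminaries}
Throughout, $0\le\beta\le\beta_c$ and $\xi=1/(\beta_c-\beta)\in(0,\infty]$. The letters $c,C$ denote positive absolute constants, which may change from line to line. Distances are in $\ell^\infty$, and $A^{+b}=\{v:\dist(v,A)\le b\}$. A \emph{box} of radius $r$ is a set $\Lambda_r(v)=\{v\}^{+r}$, and $\Lambda_r=\Lambda_r(0)$. A large box may be the whole torus. We write $|A|_r$ for the least number of boxes of radius $r$ that cover $A$, and we ignore rounding where it is harmless.

The Ising measure on a torus is $\pi(\sigma)\propto\exp(\beta\sum_{u\sim v}\sigma_u\sigma_v)$, and $\pi_B^\pm$ is the measure on $B$ with all other spins equal to $\pm1$. Let $E_Af=\pi(f\mid\sigma_{A^c})$ and
\[\Var_Af=\pi\big((f-E_Af)^2\big),\qquad \Ent_AF=\pi\Big(F\log\frac F{E_AF}\Big),\qquad \cE_A(f)=\sum_{v\in A}\Var_vf\,.\]
These increase with $A$, and we omit $A$ when it is the whole torus. We write $\sd=\sqrt{\Var}$ and $\osc=\max-\min$. For $A\subset B$, an inequality $\Ent_A(f^2)\le a\,\cE_B(f)$ holds for all $f$ if and only if it holds under every boundary condition on $B$. It implies $\Var_Af\le a\,\cE_B(f)$. The variational formula for entropy gives
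\begin{equation}\label{eq:var}
\pi\big(F\log(g/E_Ag)\big)\le\Ent_AF\qquad(F\ge0,\ g>0)\,.
\end{equation}

The generator is $\cL=\sum_v(E_v-I)$, the semigroup is $P_t=e^{t\cL}$, and $\trel=\sup_f\Var f/\cE(f)$. The mixing time $\tmix(\eps)$ is the least $t$ with $\max_x\|P_t(x,\cdot)-\pi\|_\tv\le\eps$. Cutoff means that $\tmix(\eps)/\tmix(1-\eps)\to1$ for every $\eps$. From now on,
\[\tau=\text{the relaxation time on }\T_n\,.\]
Testing with a single spin shows that $\tau\ge1$.

All chains are driven by the same Poisson clocks and uniform variables, in the order-preserving way. Let $P_t^{B,\pm}$ be the semigroup in $B$ with boundary condition $\pm$. All these semigroups, and the operators $E_A$, preserve increasing functions. If $f$ is decreasing and $g$ is increasing then, under any boundary condition,
\begin{equation}\label{eq:cens}
\langle f,g\rangle\le\langle E_Af,g\rangle\qquad\text{and}\qquad\langle f,g\rangle\le\langle P_tf,g\rangle\,.
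\end{equation}
The first inequality is FKG, and the second follows from it by differentiating in $t$. This is the mechanism behind the censoring inequality of Peres and Winkler \cite{PW}.

\subsection{Crossing estimates and spatial mixing}
We use the following known facts about the FK representation of the model (see \cite{Gr} for the Edwards--Sokal coupling). An \emph{$r$-annulus} is a set $\{u:r\le\dist(u,v)\le2r\}$. It is \emph{crossed} if an open path joins its two boundaries.
\begin{enumerate}
\item[(S1)] For $r\ge1$ and any boundary condition, an $r$-annulus is crossed with probability at most $1-c$.
\item[(S2)] This probability tends to $0$ as $r/\xi\to\infty$, uniformly in $\beta$ and in the boundary condition.
\item[(S3)] Fix $A<\infty$, and let $\beta\ge\beta_c/2$ and $1\le r\le A\xi$. A rectangle of size $r$ and fixed aspect ratio, at distance of order $r$ from the boundary, has an open crossing in the long direction with probability bounded below. Moreover $\pi^+_{\Lambda_r}(\sigma_0)\asymp r^{-1/8}$. The constants depend on $A$ but not on $\beta$ or $r$.
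\end{enumerate}
At $\beta_c$, (S1) and (S3) are due to Duminil-Copin, Hongler and Nolin \cite{DHN}, and (S1) extends to smaller $\beta$ by monotonicity. The near-critical statements are due to Duminil-Copin and Manolescu \cite[Theorems 1.3, 1.4 and \S2]{DM}, together with the fact that the correlation length is of order $\xi$ near $\beta_c$ \cite{BeD}. To pass from infinite volume to other boundary conditions, note that by (S1) a boundary at macroscopic distance raises the probability of an increasing event by at most a constant factor.

Fix a small absolute constant $p_0$. Call a set $F$ \emph{$r$-subcritical} if the FK model on the edges inside $F$ crosses each $r$-annulus with probability at most $p_0$, under every boundary condition on that annulus. Subsets inherit this property. By (S2), there is $C_0$ such that every set is $C_0\xi$-subcritical.

To handle arbitrary frozen spins we use the inequality of Ding, Song and Sun \cite[Theorem 1.1]{DSS}. It states that for a ferromagnetic Ising model on any finite graph, any vertex $o$ and any set $B\not\ni o$, the difference $\langle\sigma_o\mid\sigma_B\equiv+\rangle-\langle\sigma_o\mid\sigma_B\equiv-\rangle$ is maximized, over all external fields, by the zero field.

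\begin{lemma}\label{lem:mix}
Let $A,B,F$ be disjoint subsets of a torus. Freeze all other spins arbitrarily, and let $\mu$ be the resulting measure. For configurations $a$ on $A$ and $b$ on $B$ put $k(a,b)=\mu(a,b)/\mu(a)\mu(b)$. Suppose that $d=\dist(A,B)\ge r\ge1$.
\begin{enumerate}
\item[(a)] $|\log k|\le C|A|_r$.
\item[(b)] If $F$ is $r$-subcritical, then $|\log k|\le C|A|_r\,e^{-cd/r}$.
\item[(c)] The function $U(b)=\log\big[\mu(\sigma_A\equiv+\mid b)/\mu(\sigma_A\equiv-\mid b)\big]$ is increasing, $\osc U\le C|A|_r$, and
\[|\log\mu(a\mid b)-\log\mu(a\mid b')|\le U(b\vee b')-U(b\wedge b')\qquad\text{for all }a,b,b'.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Marginals of $\mu$ satisfy the FKG lattice condition. So for $b\le b'$ the ratio $\mu(a\mid b')/\mu(a\mid b)$ increases with $a$. Applying this to $b\wedge b'\le b$ and to $b\wedge b'\le b'$ gives the inequality in (c), since $\mu(+\mid b)$ increases and $\mu(-\mid b)$ decreases with $b$. In particular $|\log k|\le J$, where
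\[J=\osc U=\log\frac{\mu(+,+)\mu(-,-)}{\mu(+,-)\mu(-,+)}\,.\]
Split $A$ into $C|A|_r$ pieces, each inside a box of radius $r/10$, and turn them from minus to plus one at a time. This writes $J$ as a sum of the same quantities for the individual pieces, with the other pieces frozen. So we may assume that $A$ is a single piece.

Contract $A$ to a vertex $o$. The effective fields at $o$ given $\sigma_B\equiv\pm$ differ by $J/2$. Add a field at $o$ that makes them $\pm J/4$. The Ding--Song--Sun inequality then gives $\tanh(J/4)\le\rho$, where $\rho$ is the probability that $A$ is connected to $B$ in the FK model on $A\cup B\cup F$, with $A$ and $B$ each contracted. By (S1), or by finite energy when $r$ is bounded, $\rho\le1-c$. This proves (a) and (c).

For (b) we may assume that $d/r$ is large. An open path from $A$ to $B$ visits a chain of $j\asymp d/r$ distinct neighboring boxes of an $r$-grid, and there are at most $C^j$ such chains. Along each chain it crosses $cj$ disjoint $r$-annuli that avoid $A\cup B$. Hence $\rho\le(Cp_0^{\,c})^j\le e^{-j}$ for small $p_0$.
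\end{proof}

\subsection{Blocks and meshes}
Let $\alpha(r)$ be the least constant such that
\begin{equation}\label{eq:alpha}
\Ent_{\Lambda_r}(f^2)\le\alpha(r)\,\cE_{\Lambda_{7r}}(f)
\end{equation}
for all $f$ and all boundary conditions on $\Lambda_{7r}$. We enlarge the box on the right because we will have no control of the dynamics next to a frozen boundary.

We need a two-block inequality. Let $\mu$ be a measure on spins, let $G_1,G_2$ be disjoint sets, and let $k$ be their density ratio as in Lemma~\ref{lem:mix}. For $F\ge0$ with $\mu(F)=1$, put $F_i=\mu(F\mid\sigma_{G_i})$. By Jensen's inequality,
\begin{equation}\label{eq:two}
\begin{split}
\Ent F-\Ent_{G_1^c}F-\Ent_{G_2^c}F&=\mu\Big(F\log\frac{F_1F_2}F\Big)\le\log\mu(F_1F_2)\\
&\le\min\big\{\log\|k\|_\infty,\ \|k-1\|_\infty\|F-1\|_1^2\big\}\,.
\end{split}
\end{equation}
The next lemma follows the recursion of \cite{Ce,DPP}.

\begin{lemma}\label{lem:fact}
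There is $C_1$ such that, if $\Lambda$ is $r$-subcritical in a torus of side at least $100C_1r$, then
\[\Ent_\Lambda(f^2)\le C\alpha(C_1r)\,\cE_{\Lambda^{+8C_1r}}(f)\,.\]
\end{lemma}

\begin{proof}
Put $F=f^2$ and $e_v=r^{-2}\Ent_{\Lambda\cap\Lambda_{C_1r}(v)}F$. We show that $\Ent_{\Lambda\cap R}F\le C\sum_{v\in R}e_v$ for every rectangle $R$ with sides at least $r$, where a side may be a full cycle. Taking $R$ to be the torus and using \eqref{eq:alpha} then gives the lemma.

If both sides are at most $C_1r$, the bound holds with constant $1$. Otherwise let $\ell$ be the longer side. There are $q\ge c\sqrt{\ell/r}$ coverings $R=R_j\cup R_j'$ such that this side has length in $[\ell/4,3\ell/4]$ in each $R_j$ and $R_j'$, the overlaps $R_j\cap R_j'$ are pairwise disjoint, and $\dist(R\setminus R_j,R\setminus R'_j)\ge\sqrt{\ell r}$. By \eqref{eq:two}, Lemma~\ref{lem:mix}(b) and Pinsker's inequality,
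\[\big(1-Ce^{-c\sqrt{\ell/r}}\big)\Ent_{\Lambda\cap R}F\le\Ent_{\Lambda\cap R_j}F+\Ent_{\Lambda\cap R_j'}F\,.\]
Averaging over $j$, the constant for $R$ exceeds the worst constant for these smaller rectangles by a factor of at most $1+C\sqrt{r/\ell}$, if $C_1$ is large. The sides decrease geometrically, so the product of these factors is bounded.
\end{proof}

A \emph{$w$-mesh}, for $w\ge1$, is a union $\Gamma$ of horizontal and vertical lattice lines with consecutive gaps between $A_0w$ and $2A_0w$. We use it only when $w$ is less than a small multiple of the side of the torus. The components of $\cC=\Gamma^c$ are the \emph{cells}. The \emph{network} is $\cN=\Gamma^{+w}$, and the part of a cell outside $\cN$ is its \emph{core}.

Fix the absolute constant $A_0$ so that $\cC$ and $\cN$ are $10A_0w$-subcritical. For $\cC$ this is trivial. A crossing in $\cN$ must run through one of at most $C$ corridors between adjacent junctions. It then crosses $cA_0$ disjoint $w$-annuli centered on the axis of that corridor. By (S1), this has total probability at most $Ce^{-cA_0}$.

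For a set $\Lambda$, define
\[Q_\Lambda=E_{\cC\cap\Lambda}E_{\cN\cap\Lambda}\,,\qquad \mathcal R_\Lambda(f)=C\alpha(Cw)\,\cE_{\Lambda^{+Cw}}(f)\,.\]
By Lemma~\ref{lem:fact}, $\mathcal R_\Lambda(f)$ bounds $\Ent_{\cC\cap\Lambda}(f^2)+\Ent_{\cN\cap\Lambda}(f^2)$. Using \eqref{eq:var} twice, and the triangle inequality, we get
\begin{equation}\label{eq:Q}
\pi\big(f^2\log(g/Q_\Lambda g)\big)\le\mathcal R_\Lambda(f)\quad(g>0)\,,\qquad\|f-Q_\Lambda f\|_2^2\le\mathcal R_\Lambda(f)\,.
\end{equation}
Now let $\Lambda$ have diameter at most $\ell$, where $\ell\ge w$. The sets $G_1=\Lambda\setminus\cN$ and $G_2=\Lambda\cap\Gamma$ have $|\log k|\le C(\ell/w)^2$ by Lemma~\ref{lem:mix}(a). Therefore
\begin{align}
\Ent_\Lambda(f^2)&\le\mathcal R_\Lambda(f)+\min\big\{C(\ell/w)^2\pi(f^2),\ e^{C(\ell/w)^2}\Var_\Lambda f\big\}\,,\label{eq:defect}\\
\Var_\Lambda f&\le e^{C(\ell/w)^2}\mathcal R_\Lambda(f)\,.\label{eq:crude}
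\end{align}
Indeed, \eqref{eq:defect} follows from \eqref{eq:two} and the bound $\|f^2-\mu(f^2)\|_1\le3\|f\|_2\sd(f)$. For \eqref{eq:crude}, note that $Q_\Lambda$ has norm at most $1-\min k$ on functions with $E_\Lambda f=0$.

\section{Uniform estimates up to criticality}\label{sec:key}

We measure lengths in units of $L$, where
\[L=\min\{n,\,100C_0C_1\xi\}\,,\qquad K=n/L\,,\qquad\Theta=\log K\,.\]
Thus $\Theta=\log k+O(1)$, with $k$ as in Theorem~\ref{thm:cutoff}.

\subsection{Below the correlation length}
The first main estimate is proved in \S\ref{sec:below}.

\begin{proposition}\label{prop:local}
We have $\tau\ge cL^{7/4}$, and $\alpha(r)\le C(r/L)^{7/4}\tau$ for all $1\le r\le L/100$.
\end{proposition}

In the rest of this subsection we work on $\T_m$ for any $L\le m\le n$, at the same $\beta$, while $\tau$ still refers to $\T_n$. Fix a small absolute constant $c_0$. For $1\le w\le c_0L$ the proposition gives $\mathcal R_\Lambda(f)\le C\tau(w/L)^{7/4}\cE(f)$. The case $m=n$ of the next corollary contains Theorem~\ref{thm:lsi}.

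\begin{corollary}\label{cor:lsi}
On $\T_m$ we have $\Ent(f^2)\le C\tau\cE(f)$ for all $f$. Moreover,
\begin{align}
\|P_t\|_{2\to q}&\le1&&\text{for }q\ge2,\ t\ge C\tau\log q\,,\label{eq:hyper}\\
\|P_t\|_{1\to\infty}&\le\exp\big(C(m/L)^2e^{-ct/\tau}\big)&&\text{for }t\ge C\tau\,.\label{eq:ultra}
\end{align}
\end{corollary}

\begin{proof}
If $L<n$, apply Lemma~\ref{lem:fact} with $r=C_0\xi$. If $L=n$, apply \eqref{eq:defect} with $w=c_0L$ and use $\Var f\le\tau\cE(f)$. (If $c_0L<1$ here, the torus has bounded size.) This proves the log-Sobolev inequality, and \eqref{eq:hyper} is Gross's theorem (see \cite{DS}).

For \eqref{eq:ultra} we follow Davies and Simon \cite{DaS}. For all $0<w\le c_0L$,
\[\Ent(f^2)\le C\tau(w/L)^{7/4}\cE(f)+C(m/w)^2\pi(f^2)\,.\]
This is \eqref{eq:defect} when $w\ge1$, and follows from $\min\pi\ge e^{-Cm^2}$ when $w<1$. Let $f>0$, let $q=q(t)\ge2$, and put $F=(P_tf)^q$. The standard computation gives
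\[\frac d{dt}\log\|P_tf\|_q\le\frac1{\pi(F)}\Big(\frac{q'}{q^2}\Ent F-\frac2q\,\cE(\sqrt F)\Big)\,.\]
Take $w=c_0Lq^{-1/4}$ and $q'=cq^{23/16}/\tau$, with $q(0)=2$. The right side is then at most $C(m/L)^2q^{-3/2}q'$, and $q$ reaches infinity by time $C\tau$. Hence $\|P_{C\tau}\|_{2\to\infty}\le e^{C(m/L)^2}$. By Jensen's inequality, $\|P_{C\tau}\|_{q\to\infty}\le e^{C(m/L)^2/q}$. Combine this with \eqref{eq:hyper} and the identity $\|P_{2t}\|_{1\to\infty}=\|P_t\|_{2\to\infty}^2$.
\end{proof}

The next lemma provides a smoothing operator that costs little entropy and whose output is controlled by increasing functions.

\begin{lemma}\label{lem:smooth}
Let $0<w\le c_0L$ and $a=C\tau(w/L)^{7/4}$. There are increasing functions $U_i$ with $\osc U_i\le C(L/w)^2$, which depend on boxes of radius $2L$ centered on a grid of spacing about $L$, such that the following holds. For each set $A$ there is a Markov operator $Q$ that preserves $\pi$ and increasing functions, involves only the spins in $A^{+L+1}$, and satisfies
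\begin{equation}\label{eq:Q1}
\pi\big(F\log(g/Qg)\big)\le a\,\cE(\sqrt F)\,,\qquad\|f-Qf\|_2^2\le a\,\cE(f)
\end{equation}
for all $F\ge0$, $g>0$ and $f$. Let $U_A$ be the sum of those $U_i$ whose box meets $A^{+L+1}$. If $g>0$ depends only on $A$, then
\begin{equation}\label{eq:Q2}
|\log Qg(x)-\log Qg(y)|\le U_A(x\vee y)-U_A(x\wedge y)+C(m/w)^2e^{-cL/w}\,.
\end{equation}
The last term can be omitted when $A=\T_m$.
\end{lemma}

\begin{proof}
Let $\Lambda=A^{+L}$. If $w\ge1$, fix a $w$-mesh and take $Q=Q_\Lambda$, so that \eqref{eq:Q1} is \eqref{eq:Q}. For each cell, take the function of Lemma~\ref{lem:mix}(c) for its core given $\Gamma$. It has bounded oscillation and depends only on the boundary of the cell. Group these functions by location to form the $U_i$.

Let $I$ be the union of the cores of the cells contained in $\Lambda$. By Lemma~\ref{lem:mix}(b), with the network as the free set, $\log E_{\cN\cap\Lambda}g$ is within $C(m/w)^2e^{-cL/w}$ of a function of $\sigma_I$. It is exactly such a function if $A=\T_m$. The cores are independent given $\Gamma$, so Lemma~\ref{lem:mix}(c) gives \eqref{eq:Q2}.

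If $w<1$, let $Q$ be the product of the operators $(1-w^2)I+w^2E_v$ over $v\in\Lambda$, in any order. By concavity of the logarithm and \eqref{eq:var}, the first expression in \eqref{eq:Q1} is at most $w^2\sum_v\Ent_vF\le Cw^2\cE(\sqrt F)$. This suffices because $\tau\ge cL^{7/4}$. The second bound follows on taking $F=g=1+\eps f$ with $\eps\to0$. Changing one spin of $x$ changes the kernel $Q(x,z)$, for $z\in\{\pm1\}^\Lambda$, by a factor of at most $C/w^2$. So \eqref{eq:Q2} holds with the $U_i$ formed from the functions $C\log(2/w)\,\sigma_v$.
\end{proof}

\begin{lemma}\label{lem:decomp}
There is a time $s_1=C\tau$ with the following property. For every $M\ge C$ there is a function $U$, a sum of at most $C(m/L)^2$ increasing functions of boxes of radius $2L$, each of oscillation at most $CM^5$, such that whenever $\|\varphi\|_2\le1$,
\[P_{s_1}\varphi=\varphi'+e\,,\qquad U\pm\varphi'\text{ are increasing}\,,\qquad\|e\|_2\le\|\varphi\|_2/M\,.\]
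\end{lemma}

\begin{proof}
We may assume $\|\varphi\|_2=1$. Then $\psi=P_{s_1}\varphi$ has $\|\psi\|_4\le1$ and $\cE(\psi)\le1/\tau$. Use Lemma~\ref{lem:smooth} with $A=\T_m$ and $w=L/M^2$, and set $\varphi'=Q(\psi\mathbf 1_{|\psi|\le2M})$. Then $\|e\|_2\le CM^{-7/4}+1/(2M)\le1/M$. By \eqref{eq:Q2}, applied to $2M+\psi\mathbf 1_{|\psi|\le2M}$, we may take $U=4M\sum_iU_i$.
\end{proof}

\subsection{Above the correlation length}\label{sec:keyabove}
Here we work on $\T_n$ and assume that $K$ exceeds a large absolute constant. Let $g$ be an increasing function of $\sigma_A$ with $|g|\le1$, and let $B=A^{+bL}$ with $b\ge1$. For every $t\ge0$,
\begin{equation}\label{eq:loc}
P_t^{B,-}g\le P_tg\le P_t^{B,+}g\,,\qquad\pi\big(P_t^{B,+}g-P_t^{B,-}g\big)\le\pi_B^+(g)-\pi_B^-(g)\le C|A|_L\,e^{-cb}\,.
\end{equation}
The middle inequality holds because $\pi$ lies stochastically between $\pi_B^-$ and $\pi_B^+$, which are invariant for $P_t^{B,\mp}$ respectively. The last one is Lemma~\ref{lem:mix}(b). So the dynamics is local when started from equilibrium. The two remaining estimates concern other initial states, and are proved in \S\ref{sec:above}.

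Let $X$ be the chain started from an arbitrary state, $X^\pm$ the chains started from the two extreme states, and $Y$ a stationary chain. Both $X_t$ and $Y_t$ lie between $X_t^-$ and $X_t^+$. Let $\cF_t$ be generated by $Y_0$ and the updates up to time $t$. Set
\[s_0=C\tau\log\Theta\,,\qquad t_0=\tau(\Theta+20\sqrt\Theta)\,,\qquad p_*=K^{-1}e^{-19\sqrt\Theta}\,,\]
with a sufficiently large constant in $s_0$. For a set $A$, let $(Z_t^{A,\pm})_{t\ge s_0}$ be the chain in $A^{+\Theta^3L}$ with boundary condition $\pm$, started at time $s_0$ from $X^\pm_{s_0}$. On that set, $Z^{A,-}_t\le X_t^-\le X_t^+\le Z_t^{A,+}$. Given $\cF_{s_0}$, these pairs of chains are independent for sets whose enlargements are disjoint.

\begin{lemma}\label{lem:damage}
Let $A$ have diameter at most $2\Theta^{17}L$, and let $g:\{\pm1\}^A\to[0,1]$ be increasing. For $t\ge t_0$,
\[\Big\|\E\big[g(Z_t^{A,+})-g(Z_t^{A,-})\mid\cF_{s_0}\big]\Big\|_{100\Theta}\le p_*/e\,.\]
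\end{lemma}

\begin{proposition}\label{prop:speed}
Let $A$ be a box of radius $2L$, let $g:\{\pm1\}^A\to[0,1]$ be increasing, and let $B=A^{+\Theta^{13}L}$. For every initial state, every $t\ge t_0+\tau$ and every $s\ge0$,
\[\E\big[(P_s^{B,+}g-P_s^{B,-}g)(X_t)\big]\le K^{-23}\,.\]
\end{proposition}

\section{Cutoff up to the critical window}\label{sec:cutoff}

In \S\ref{sec:upper} and \S\ref{sec:lower} we assume that $K$ exceeds a large absolute constant.

\subsection{Upper bound modulo the estimates of \S\ref{sec:key}}\label{sec:upper}
We start with the variant of the Miller--Peres lemma. Only the size of the perturbation is assumed to be independent across coordinates.

\begin{lemma}\label{lem:MP}
Let $\pi_i$ be finitely many probability measures on finite sets, and let $H_i\subset L^2(\pi_i)$ be the subspace of mean-zero functions. Let $(a_i,\Delta_i)$ be independent random pairs with $a_i\in H_i$ and $\|a_i\|\le\frac12$. Let $\zeta_i\in H_i$ be random, with arbitrary dependence, such that $\|\zeta_i-a_i\|\le\Delta_i$. Then
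\[\Big\|\E\bigotimes_i(1+\zeta_i)\Big\|^2\le\prod_i(1+2p_i^2)\,,\qquad\text{where }p_i=\E\Delta_i+\|\E a_i\|\,.\]
\end{lemma}

\begin{proof}
Put $b_i=a_i-\E a_i$ and $d_i=\zeta_i-b_i$. Then $\E\|b_i\|^2\le\frac14$ and $\|d_i\|\le\Delta_i+\|\E a_i\|$. Let $\varphi=\sum_T\varphi^T$ be the orthogonal decomposition of a test function, with $\varphi^T\in\bigotimes_{i\in T}H_i$. Expanding the product,
\[\Big\langle\varphi,\bigotimes_i(1+\zeta_i)\Big\rangle=\sum_I\Big\langle\varphi_I,\bigotimes_{i\in I}d_i\Big\rangle\,,\qquad\varphi_I=\sum_{T\supset I}\Big\langle\varphi^T,\bigotimes_{i\in T\setminus I}b_i\Big\rangle\in\bigotimes_{i\in I}H_i\,,\]
where the last pairing is taken only in the coordinates of $T\setminus I$. The $b_i$ are independent and centered, so $\E\|\varphi_I\|^2\le\sum_{T\supset I}4^{-|T\setminus I|}\|\varphi^T\|^2$. Hence $\sum_I2^{-|I|}\E\|\varphi_I\|^2\le\|\varphi\|^2$.

Since $\varphi_I$ is independent of $(\Delta_i)_{i\in I}$, the expectation of the sum over $I$ is at most
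\[\sum_I\E\|\varphi_I\|\prod_{i\in I}p_i\le\|\varphi\|\Big(\sum_I\prod_{i\in I}2p_i^2\Big)^{1/2},\]
by Cauchy--Schwarz.
\end{proof}

\subsubsection*{Comparison with small tori}
Let $b=\Theta^{14}L$ and $R=\Theta^{17}L$. Partition $\T_n$ into rectangles with sides between $R$ and $2R$. Let $B_i$ and $S_i$ be obtained from the $i$-th rectangle by removing margins of width $b$ and $3b$, and put $S=\bigcup_iS_i$. Embed each $B_i$ in its own torus of side $10R$, with Ising measure $\pi'$ and semigroup $P'_t$.

Under either $\pi$ or $\bigotimes\pi'$, condition on the spins outside $\bigcup_iB_i^{+b/2}$ and apply Lemma~\ref{lem:mix}(b). This shows that
\begin{equation}\label{eq:prod}
\text{the marginals of $\pi$ and $\textstyle\bigotimes\pi'$ on $\textstyle\bigcup_iB_i$ agree up to a factor $1\pm K^{-20}$.}
\end{equation}

Let $M=e^{\sqrt\Theta}$ and $J=\lceil11\sqrt\Theta\rceil$. By \eqref{eq:ultra} there is $s_2=C\tau\log\Theta$ with $\|P'_{s_2}\|_{2\to\infty}^2\le\frac54$. Set $s=Js_1+s_2\le C\tau\sqrt\Theta$. For a configuration $x$, start the $i$-th small torus from $\pi'(\,\cdot\mid\sigma_{B_i}=x_{B_i})$, and let $1+\zeta_i(x)$ be its density at time $s$ with respect to $\pi'$. Then $\|\zeta_i(x)\|\le\frac12$.

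We claim that there is an increasing function $W_i$ of $\sigma_{B_i}$, with $\osc W_i\le M^6$, such that
\begin{equation}\label{eq:feller}
\|\zeta_i(y)-\zeta_i(x)\|\le W_i(y)-W_i(x)+K^{-10}\qquad\text{for }x\le y\,.
\end{equation}
Let $\|\varphi\|_2\le1$. Apply Lemma~\ref{lem:decomp} to $\varphi$ and then to each successive remainder, $J$ times in all, and finally apply $P'_{s_2}$. This writes $P'_s\varphi=\varphi''+e$, where $\|e\|_\infty\le2M^{-J}\le2K^{-11}$ and $U^*\pm\varphi''$ are increasing for $U^*=\sum_{j<J}P'_{js_1+s_2}U$. The function $U^*$ does not depend on $\varphi$, and $\osc U^*\le CJM^5\Theta^{34}\le M^6$. Take $W_i=\pi'(U^*\mid\sigma_{B_i})$. A monotone coupling of the two initial laws gives \eqref{eq:feller}.

\subsubsection*{An inequality for the entropy}
Fix an initial state and a time $t\ge t_0+\tau$. Let $f$ be the density of $X_{t+s}$, and let $h=\pi(f\mid\sigma_S)^{1/2}$, so that $\|h\|_2=1$. Take $Q$ from Lemma~\ref{lem:smooth} with $A=S$ and $w=L/\Theta^2$. By \eqref{eq:Q1},
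\begin{equation}\label{eq:split}
\Ent f=\Ent_{S^c}f+2\pi(f\log h)\le\Ent_{S^c}f+C\tau\Theta^{-7/2}\cE(\sqrt f)+2\,\E\log Qh(X_{t+s})\,.
\end{equation}

To bound the last term, start the small tori at time $t$ from $x=X_t$, as above. Use the updates of $X$ inside the sets $B_i$, and fresh randomness elsewhere. Let $\tilde X$ be the resulting configuration on $\bigcup_iB_i$ at time $t+s$. Given $\cF_t$, the small tori are independent at that time, with densities $1+\zeta_i(X_t)$.

Consider a summand of $U_S$, and enlarge its box by $\Theta^{13}L$. The enlarged box lies well inside some $B_i$. There, both $X_{t+s}$ and $\tilde X$ lie between the chains with minus and plus boundary started from $X_t$. By \eqref{eq:Q2} and Proposition~\ref{prop:speed},
\[\E\big|\log Qh(X_{t+s})-\log Qh(\tilde X)\big|\le CK^2\Theta^4\big(K^{-23}+e^{-c\Theta^2}\big)\le K^{-20}\,.\]

Next condition on $\cF_{s_0}$, and apply Lemma~\ref{lem:MP} to $\zeta_i(X_t)$, with
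\[a_i=\zeta_i(Z_t^{B_i,-})\,,\qquad\Delta_i=W_i(Z_t^{B_i,+})-W_i(Z_t^{B_i,-})+K^{-10}\,.\]
The hypotheses hold by \eqref{eq:feller}. We also have $\|\zeta_i(Y_t)-a_i\|\le\Delta_i$, so
\[p_i\le2\,\E[\Delta_i\mid\cF_{s_0}]+\big\|(P_{t-s_0}\zeta_i)(Y_{s_0})\big\|\,.\]
By Lemma~\ref{lem:damage}, the first term has $L^2$ norm at most $2M^6p_*$. By \eqref{eq:prod}, $\|\pi(\zeta_i)\|\le K^{-20}$. The spectral gap, applied to each coordinate of $\zeta_i$, then bounds the $L^2$ norm of the second term by $e^{-(t-s_0)/\tau}+K^{-20}\le p_*$. There are fewer than $K^2$ rectangles, so $\sum_i\E p_i^2\le e^{-\sqrt\Theta}$.

By \eqref{eq:prod}, $Qh$ has norm at most $1+K^{-20}$ under $\bigotimes\pi'$. Jensen's inequality, Cauchy--Schwarz and Lemma~\ref{lem:MP} now give
\[\E\log Qh(\tilde X)\le\E\log\E\big[Qh(\tilde X)\mid\cF_{s_0}\big]\le K^{-20}+\sum_i\E p_i^2\le2e^{-\sqrt\Theta}\,.\]

Finally, Lemma~\ref{lem:fact} and Proposition~\ref{prop:local} give $\Ent_{S^c}f\le C\tau\,\cE_{(S^c)^{+L}}(\sqrt f)$. Average \eqref{eq:split} over all translates of the partition. Each site lies in $(S^c)^{+L}$ for a fraction at most $Cb/R=C\Theta^{-3}$ of them. Therefore
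\begin{equation}\label{eq:ent}
\Ent f\le C\tau\Theta^{-3}\,\cE(\sqrt f)+Ce^{-\sqrt\Theta}\,.
\end{equation}

Let $f_u$ be the density of $X_u$ and $H(u)=\Ent f_u$. Then $H'(u)\le-4\cE(\sqrt{f_u})$, and \eqref{eq:ent} holds for all $u\ge t_0+\tau+s$. At the first such time, $H\le CK^2$ by \eqref{eq:ultra}. After a further time $\tau$ we get $H\le CK^2e^{-c\Theta^3}+Ce^{-\sqrt\Theta}$. By Pinsker's inequality,
\begin{equation}\label{eq:UB}
\max_x\|P_t(x,\cdot)-\pi\|_\tv\le Ce^{-\sqrt\Theta/2}\qquad\text{for }t\ge\tau(\Theta+C\sqrt\Theta)\,.
\end{equation}

\subsection{Lower bound on the mixing time}\label{sec:lower}
We first find a local increasing function that decays at rate close to $1/\tau$. Let $\varphi$ be a normalized eigenfunction of $-\cL$ with eigenvalue $1/\tau$. Apply Lemma~\ref{lem:decomp} with a constant $M$ so large that $\langle\varphi',\varphi\rangle\ge c$. Then $\sd(P_t\varphi')\ge ce^{-t/\tau}$. The functions $P_t(U\pm\varphi')$ are increasing, so their covariance is nonnegative. That is, $\sd(P_tU)\ge\sd(P_t\varphi')$.

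Put $t_*=\tau\Theta^3$. By the triangle inequality, there are a box $A$ of radius $2L$ and an increasing $g:\{\pm1\}^A\to[0,1]$ such that $v(t)=\sd(P_tg)$ satisfies
\[v(t_*)\ge cK^{-2}e^{-\Theta^3}\ge e^{-\Theta^3-3\Theta}\,.\]
By the spectral theorem $\log v$ is convex, and $v(0)\le1$. So the decay rate $-(\log v)'$ is at most $(1+3\Theta^{-2})/\tau$ after time $t_*$, and at most $3/\tau$ after time $t_*/2$. Let
\[\psi=\frac{P_{t_*}g-\pi(g)}{v(t_*)}\,,\qquad u=\tau(\Theta-6\log\Theta)\,,\qquad\rho=\|P_u\psi\|_2\,.\]
The bounds on the decay rate, together with \eqref{eq:hyper}, give $\rho\ge\Theta^6/(2K)$ and $\|P_u\psi\|_4\le C\rho$. Since $P_u\psi$ has mean zero, it follows that $\pi(P_u\psi\ge c\rho)\ge c$.

We now localize. Let $B=A^{+\Theta^4L}$, $B'=B^{+\Theta^4L}$ and $\tilde\psi=(P^{B,+}_{t_*}g-\pi(g))/v(t_*)$. This is an increasing function of $\sigma_B$, bounded by $e^{2\Theta^3}$. By \eqref{eq:loc},
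\[\|\tilde\psi-\psi\|_2+\|P_u^{B',-}\tilde\psi-P_u\psi\|_2\le e^{-c\Theta^4}\,,\qquad\pi\big(P_u^{B',-}(\tilde\psi^2)\big)\le2\,.\]
Hence some configuration $x$ on $B'$ satisfies $P_u^{B',-}\tilde\psi(x)\ge c\rho$ and $P_u^{B',-}(\tilde\psi^2)(x)\le C$.

Take $N=\lfloor K^2/\Theta^{10}\rfloor$ translates of $B'$ at mutual distances at least $\Theta^4L$, and let $\Psi$ be the sum of the corresponding translates of $\tilde\psi$. In each of these boxes, $X^+$ dominates the chain with minus boundary started from $x$. So $\Psi(X_u^+)$ is at least a sum of $N$ independent variables, each with mean at least $c\rho$ and variance at most $C$. Under $\pi$, the mean of $\Psi$ is at most $1$, and its variance is at most $3N$ by Lemma~\ref{lem:mix}(b). Since $N\rho^2\ge c\Theta^2$, Chebyshev's inequality gives
\begin{equation}\label{eq:LB}
\|P_u(+,\cdot)-\pi\|_\tv\ge1-C\Theta^{-2}\qquad\text{at }u=\tau(\Theta-6\log\Theta)\,.
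\end{equation}

\subsection{Proof of Theorem~\ref{thm:cutoff}}
If $K$ is large in terms of $\eps$, then \eqref{eq:UB} and \eqref{eq:LB} give \eqref{eq:main} for both mixing times. For the remaining bounded range of $K$, \eqref{eq:ultra} gives $\tmix(\eps)\le C_\eps\tau$, which again implies \eqref{eq:main}.

Thus (3) implies (1) and (2). If (3) fails, then $\tmix(\frac14)\le C'\trel$ along a subsequence, for some $C'$. So (2) fails. Since $\tmix(\eps)\ge\trel\log\frac1{2\eps}$ for every reversible chain (see \cite{LP}), taking $\eps$ small shows that (1) fails too. \qed

\section{Analysis below the correlation length: Proof of Proposition~\ref{prop:local}}\label{sec:below}

This section uses only \S\ref{sec:frame}. If $L$ is bounded, the proposition is trivial. So we assume that $L$ is large. Then $\beta\ge\beta_c/2$, and (S3) applies at all scales up to $L$.

\subsection{Slow increasing functions}
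For $1\le\ell\le L/10$ and an increasing function $u$ of $\sigma_{\Lambda_\ell}$, put
\[\Inf_\ell(u)=\pi^+_{\Lambda_{2\ell}}(u)-\pi^-_{\Lambda_{2\ell}}(u)\,,\qquad T(\ell)=\sup_u\frac{\Inf_\ell(u)^2}{\cE(u)}\,.\]
Here $\cE$ is the Dirichlet form on $\T_n$, and the supremum is over nonconstant $u$. The next lemma is a scale-by-scale form of the classical lower bound on $\trel$ obtained by testing with the magnetization (see \cite{LS12}).

\begin{lemma}\label{lem:growth}
$T(\ell)\le C(\ell/L)^{7/4}\tau$. In particular $\tau\ge cL^{7/4}$, since $T(1)\ge c$.
\end{lemma}

\begin{proof}
Let $\ell'=\lfloor L/10\rfloor$. By Lemma~\ref{lem:mix}(a), $\Inf_{\ell'}(u)\le C\sd(u)$, so $T(\ell')\le C\tau$.

Now let $u$ be an increasing function of $\sigma_{\Lambda_\ell}$. Couple $\pi^+_{\Lambda_{3\ell'}}$ and $\pi^-_{\Lambda_{3\ell'}}$ by using the same wired FK configuration and the same cluster signs, except on the boundary cluster. This coupling is monotone. Consider the event that $\Lambda_{2\ell}\setminus\Lambda_\ell$ contains an open circuit around $\Lambda_\ell$ that is connected to the boundary. By FKG and (S3), its probability is at least
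\[c\,\pi^+_{\Lambda_{3\ell'}}(\sigma_0)/\pi^+_{\Lambda_{\ell-1}}(\sigma_0)\ge c(\ell/\ell')^{1/8}\,.\]
Condition on the outermost such circuit and the edges outside it. Inside, the two configurations have the plus and minus Ising laws on a subset of $\Lambda_{2\ell}$. Hence
\[\pi^+_{\Lambda_{3\ell'}}(u)-\pi^-_{\Lambda_{3\ell'}}(u)\ge c(\ell/\ell')^{1/8}\Inf_\ell(u)\,.\]
Let $u'$ be the sum of $N\ge c(\ell'/\ell)^2$ translates of $u$ with disjoint supports in $\Lambda_{\ell'}$. Then $\cE(u')=N\cE(u)$. Also $\Lambda_{2\ell'}\subset\Lambda_{3\ell'}(v)$ for $v\in\Lambda_{\ell'}$, so $\Inf_{\ell'}(u')\ge cN(\ell/\ell')^{1/8}\Inf_\ell(u)$. Thus $T(\ell')\ge c(\ell'/\ell)^{7/4}T(\ell)$.
\end{proof}

Next we show that an increasing function either varies on small scales or feels the boundary.

\begin{lemma}\label{lem:vis}
Let $\eps$ be small and $C/\eps\le\ell\le L/10$. For every increasing function $u$ of $\sigma_{\Lambda_\ell}$,
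\[\Var u\le C\alpha(C\eps\ell)\,\cE(u)+C_\eps\Inf_\ell(u)^2\,.\]
\end{lemma}

\begin{proof}
Take an $\eps\ell$-mesh. Let $D_j$ be the cells contained in $\Lambda_{3\ell/2}$, let $I$ be the union of their cores, and let $g=\pi(u\mid\sigma_I)$, an increasing function. Given $\sigma_I$, conditioning further on all spins outside $\cN\cap\Lambda_{5\ell/4}$ changes the law on $\cN\cap\Lambda_\ell$ by a bounded factor, by Lemma~\ref{lem:mix}(b). It therefore changes the conditional variance of $u$ by a bounded factor, and $\|u-g\|_2^2\le C\Var_\cN u$. Since
\[\sd(u)\le\|u-E_\cC u\|_2+\|u-g\|_2+\osc(E_\cC g)\,,\]
Lemma~\ref{lem:fact} reduces the claim to $\osc(E_\cC g)\le C_\eps\Inf_\ell(u)$. Note that $\osc(E_\cC g)=\lambda^+(g)-\lambda^-(g)$, where $\lambda^\pm=\bigotimes_j\pi_{D_j}^\pm$.

Couple $\pi^\pm_{\Lambda_{2\ell}}$ as in the previous proof. Let $\mathcal O$ be the event that each $D_j\setminus I$ contains an open circuit around its core that is connected to the boundary. By (S3) and FKG, $\mathcal O$ has probability at least $c_\eps$. If $\nu^\pm$ are the laws of the two spin configurations given $\mathcal O$, then $\Inf_\ell(u)\ge c_\eps(\nu^+(u)-\nu^-(u))$.

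Under the plus boundary condition, the probability of $\mathcal O$ given the spins is an increasing function of the spins. Indeed, $\mathcal O$ is then an increasing event for independent percolation on the edges between plus spins. So $\nu^+$ has an increasing density with respect to $\pi^+_{\Lambda_{2\ell}}$, and FKG gives
\[\nu^+(u\mid\sigma_I)\ge\pi^+_{\Lambda_{2\ell}}(u\mid\sigma_I)\ge g\,.\]
Next condition on the outermost circuit in each $D_j\setminus I$ and on all edges outside these circuits. The interiors are then independent Ising models with plus boundary, on subsets of the $D_j$. Hence $\nu^+(u)\ge\nu^+(g)\ge\lambda^+(g)$. In the same way, $\nu^-(u)\le\lambda^-(g)$.
\end{proof}

The following observation produces local functions with small Dirichlet form.

\begin{lemma}\label{lem:res}
Let $g$ be a monotone function of $\sigma_B$, let $\lambda>0$, and let $R^\pm g=\int_0^\infty\lambda e^{-\lambda t}P_t^{B,\pm}g\,dt$. Then on the torus, $\cE(R^\pm g)\le\lambda(\osc g)^2$.
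\end{lemma}

\begin{proof}
By symmetry it is enough to treat $u=R^+g$, with $g$ increasing and $0\le g\le1$. Since $u$ is increasing, $\cL u\le\cL^{B,+}u=\lambda(u-g)\le\lambda$ pointwise, where $\cL^{B,+}$ is the generator with plus boundary. As $\pi(\cL u)=0$, we get $\cE(u)=\pi\big((1-u)\cL u\big)\le\lambda$.
\end{proof}

\subsection{From increasing functions to all functions}
Let $r$ maximize $\alpha(r)/r^{7/4}$ over the integers in $[1,L/100]$, and write $\alpha=\alpha(r)$. It suffices to prove the proposition for this $r$. If $r$ is bounded, it follows from $\tau\ge cL^{7/4}$. By Lemma~\ref{lem:growth}, it is then enough to find an absolute constant $\eta>0$ for which
\begin{equation}\label{eq:contra}
r\ge1/\eta\qquad\text{and}\qquad T(4r)\le\eta\,\alpha
\end{equation}
is impossible. Say that a statement with a parameter $\delta$ holds \emph{eventually} if it follows from \eqref{eq:contra} once $\eta$ is small enough in terms of $\delta$. By the choice of $r$,
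\begin{equation}\label{eq:max}
\alpha(C\eps r)\le C\eps\,\alpha\qquad\text{for small $\eps$ with $\eps r\ge1$}\,.
\end{equation}
Together with Lemma~\ref{lem:vis}, this shows that for every $\delta>0$, eventually
\begin{equation}\label{eq:mono}
\Var u\le\delta\alpha\,\cE(u)\qquad\text{for all monotone functions $u$ of $\sigma_{\Lambda_{4r}}$}\,.
\end{equation}

\begin{claim}\label{cl:inc}
For every $\delta>0$, eventually the following holds. Let $\mu$ be the Ising measure on $\Lambda_{6r}$ with any boundary condition, and let $P_t^\mu$ be its semigroup. For every increasing $g$ with values in $[0,1]$, the function $u=P^\mu_{\delta\alpha}g$ satisfies $\Var_{\Lambda_r}u\le\delta$ under $\mu$.
\end{claim}

\begin{proof}
Norms and inner products refer to $\mu$. The Dirichlet form of $u$ is at most $1/(\delta\alpha)$. Let $\theta\in(0,1)$ be small. Take $Q=Q_{\Lambda_{2r}}$ for an $\eps r$-mesh. By \eqref{eq:Q} and \eqref{eq:max}, we can choose $\eps=\eps(\delta,\theta)$ so that $\|Qu-u\|_2\le\theta$.

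Let $\check u(\sigma)$ be the value of $Qu$ after all spins in $\Lambda_r$ are set to minus. Then $\check u$ is increasing, $\check u\le Qu$, and $\check u$ does not depend on $\Lambda_r$. We will show that $\mu(Qu-\check u)$ is small.

Let $\chi$ be the density of $\mu(\,\cdot\mid\sigma_{\Lambda_r}\equiv-)$, and let
\[\rho=Q^*\chi=E_{\cN\cap\Lambda_{2r}}E_{\cC\cap\Lambda_{2r}}\chi\,.\]
This is a decreasing function of $\sigma_{\Lambda_{2r+1}}$ with mean one. The function $E_{\cC\cap\Lambda_{2r}}\chi$ depends only on $\Gamma\cap\Lambda_{3r/2}$, which is at distance at least $\eps r$ from the complement of $\cN\cap\Lambda_{2r}$. Hence $\rho\le C_\eps$ by Lemma~\ref{lem:mix}(a).

Put $\lambda=C_\eps^2/(\theta^2\delta\alpha)$ and $R=\int_0^\infty\lambda e^{-\lambda t}P^\mu_t\,dt$. By the spectral theorem $\|Ru-u\|_2^2\le1/(\lambda\delta\alpha)$, so $|\langle\rho,Ru-u\rangle|\le\theta$. By \eqref{eq:cens},
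\[\langle\rho,u\rangle=\langle\chi,Qu\rangle=\langle\chi,\check u\rangle\le\langle\rho,\check u\rangle\le\langle R\rho,\check u\rangle\,.\]
It follows that
\begin{equation}\label{eq:push}
\langle R\rho,\,Qu-\check u\rangle\le\langle R\rho,\,Qu-u\rangle+\langle\rho,\,Ru-u\rangle\le\theta\,\|R\rho\|_2+\theta\,.
\end{equation}

It remains to bound $R\rho$ above and below, with constants independent of $\eps$. Let $R^\pm$ be the operators of Lemma~\ref{lem:res} for $B=\Lambda_{4r}$. Since $\rho$ is decreasing, $R^+\rho\le R\rho\le R^-\rho$. The functions $R^\pm\rho$ are decreasing, so by Lemma~\ref{lem:mix}(a),
\[\mu(R^+\rho)\ge\pi_B^+(R^+\rho)=\pi^+_B(\rho)\ge c\,,\qquad\mu(R^-\rho)\le\pi_B^-(\rho)\le C\,.\]
By Lemma~\ref{lem:res}, their Dirichlet forms on the torus are at most $\lambda C_\eps^2=C_{\delta,\theta}/\alpha$. The marginals of $\mu$ and $\pi$ on $B$ agree up to a bounded factor. So \eqref{eq:mono} shows that eventually $R^\pm\rho$ have standard deviation at most $\theta$ under $\mu$. Then $\|R\rho\|_2\le C$. Since $0\le Qu-\check u\le1$, the left side of \eqref{eq:push} is at least $c\,\mu(Qu-\check u)-\theta$. Therefore
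\[\Var_{\Lambda_r}u\le\mu\big((u-\check u)^2\big)\le\mu|u-\check u|\le C\theta\,,\]
and we take $\theta=\delta/C$.
\end{proof}

\begin{claim}\label{cl:all}
For every $\delta>0$, eventually $\Var_{\Lambda_r}f\le\delta\alpha\,\cE_{\Lambda_{7r}}(f)$ for all $f$.
\end{claim}

\begin{proof}
Normalize $f$ so that $\alpha\,\cE_{\Lambda_{7r}}(f)=1$. By \eqref{eq:crude} and \eqref{eq:max}, for a mesh of fixed relative size, $\Var_{\Lambda_{6r}}f\le C$.

Let $Q=Q_{\Lambda_{6r}}$ for an $\eps r$-mesh. Let $P$ run the dynamics in $\Lambda_{6r}$ for time $\delta'\alpha$, with the exterior frozen. By the spectral theorem, \eqref{eq:Q} and \eqref{eq:max},
\[\|f-PQf\|_2\le\|f-Pf\|_2+\|f-Qf\|_2\le\sqrt{\delta'}+C\sqrt\eps\,.\]
Fix the exterior, and let $\mu$ be the conditional measure. Apply Lemma~\ref{lem:mix}(a,c) to $A=\Lambda_{6r}\setminus\cN$ and $B=\Lambda_{6r}\cap\Gamma$. For $b\le b'$ it gives $|\mu(a\mid b')-\mu(a\mid b)|\le C_\eps\,\mu(a)\,(U(b')-U(b))$, where $\osc U\le C_\eps$. So the functions $C_\eps\sd_\mu(f)\,U\pm Qf$ are increasing. Thus $Qf$ is a difference of two increasing functions with oscillation at most $C_\eps\sd_\mu(f)$.

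Apply Claim~\ref{cl:inc} to both functions, with parameter $\delta'$, and average over the exterior. Eventually,
\[\Var_{\Lambda_r}(PQf)\le C_\eps\delta'\Var_{\Lambda_{6r}}f\le C_\eps\delta'\,.\]
Choose first $\eps$ and then $\delta'$ small.
\end{proof}

By \eqref{eq:defect} with $w=\eps r$, together with \eqref{eq:max} and Claim~\ref{cl:all}, eventually
\[\Ent_{\Lambda_r}(f^2)\le(C\eps+C_\eps\delta)\,\alpha\,\cE_{\Lambda_{7r}}(f)\qquad\text{for all }f\,.\]
Choose $\eps$, and then $\delta$, so that $C\eps+C_\eps\delta\le\frac12$. This contradicts the definition of $\alpha$. So \eqref{eq:contra} is impossible for some absolute $\eta>0$, and Proposition~\ref{prop:local} follows. \qed

\section{Analysis above the correlation length}\label{sec:above}

We return to the setting of \S\ref{sec:keyabove}.

\subsection{The extreme chains: Proof of Lemma~\ref{lem:damage}}
Let $B=A^{+\Theta^3L}$. We first show that the law of $X^+_{s_0}$ on $B$ has density at most $2$ with respect to $\pi$. By reversibility this density is increasing, so it is enough to bound it at the all-plus configuration.

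Take $N\ge cK^2\Theta^{-34}$ translates of $B$ at mutual distances at least $\Theta^2L$, and let $\mathcal A$ be the event that all of them are entirely plus. By Harris's theorem \cite{Ha}, the law of a monotone spin dynamics started from a deterministic state is positively associated. Using this, then \eqref{eq:ultra}, and then Lemma~\ref{lem:mix}(b),
\[\P(X_{s_0}^+\equiv+\text{ on }B)^N\le\P(X^+_{s_0}\in\mathcal A)\le e^{CK^2e^{-cs_0/\tau}}\pi(\mathcal A)\le2e^{CK^2e^{-cs_0/\tau}}\pi(\sigma_B\equiv+)^N\,.\]
If the constant in $s_0$ is large, the prefactor is at most $2^N$. This gives the density bound. The same bound holds for $X^-_{s_0}$.

Let $q=100\Theta$ and $u=t-s_0$. The conditional expectation in the lemma is $P_u^{B,+}g(X^+_{s_0})-P_u^{B,-}g(X^-_{s_0})$. By the density bound, \eqref{eq:loc} and \eqref{eq:hyper}, its $L^q$ norm is at most
\[2\sum_\pm\|P_u^{B,\pm}g-\pi(g)\|_q\le4\|P_ug-\pi(g)\|_q+4e^{-c\Theta^3/q}\le\Theta^Ce^{-t/\tau}+4e^{-c\Theta^2}\,.\]
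For $t\ge t_0$ this is at most $p_*/e$. \qed

\subsection{Locality from an arbitrary state: Proof of Proposition~\ref{prop:speed}}
We use Lemma~\ref{lem:smooth} with $w=L/\Theta^2$. Thus $a=C\tau\Theta^{-7/2}$, each $U_i$ has oscillation at most $C\Theta^4$, and the last term of \eqref{eq:Q2} is at most $1$.

Let $m\ge\Theta^{12}$ be a real parameter. Fix an absolute constant $\kappa$ such that the right side of \eqref{eq:loc} is at most $e^{-4m}$ whenever $A$ is a box of radius at most $\kappa mL$ and $b\ge\kappa m/2$. The next claim is where the dimension matters.

\begin{claim}\label{cl:total}
If $A$ is a box of radius at most $2\kappa mL$ and $t\ge t_0$, then $U_A(X_t^+)-U_A(X_t^-)\le m/10$ with probability at least $1-K^{-30}$.
\end{claim}

\begin{proof}
The sum $U_A$ has at most $C(m\wedge K)^2\le CmK$ terms. Normalize each term to take values in $[0,1]$, and bound its increment by that of the corresponding chains $Z^\pm$. Split the terms into $C\Theta^6$ classes, so that within a class these bounds are independent given $\cF_{s_0}$. By Lemma~\ref{lem:damage} and Markov's inequality, all their conditional means are at most $p_*$, except with probability $CK^{-98}$.

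A sum of independent $[0,1]$-valued variables exceeds twice its mean by $y$ with probability at most $e^{-y}$. Take $y=40\Theta$. With the required probability,
\[U_A(X_t^+)-U_A(X_t^-)\le C\Theta^{10}(mKp_*+\Theta)\le m/10\,.\qedhere\]
\end{proof}

Let $\cD_m$ be the class of nonnegative functions $D=g-g'$, where $g$ and $g'$ are increasing, bounded by $1$ in absolute value, and depend on a common box of radius $\kappa mL$. Let $\mathsf H(m,t,\eta)$ be the statement that, for every initial state and every $D\in\cD_m$,
\[\P\big(D(X_t)>e^m\pi(D)+e^{-m}\big)\le\eta\,.\]
By the Markov property, it remains true when $t$ is increased.

\begin{claim}\label{cl:step}
Let $m\ge\Theta^{12}$, $t\ge t_0$ and $s=300a$. Then $\mathsf H(10m,t,\eta)$ implies $\mathsf H(m,t+s,\eta+K^{-25})$.
\end{claim}

\begin{proof}
Let $D=g-g'\in\cD_m$, and let $A$ be the concentric box of radius $2\kappa mL$. Put $\delta=\pi(D)+e^{-2m}$, and for $0\le u\le s$ let
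\[h_u=\delta+P^{A,+}_{s-u}g-P^{A,-}_{s-u}g'\,.\]
By \eqref{eq:loc}, $h_u\ge\delta+P_{s-u}D$ and $\pi(h_u)\le2\delta$. Let $Q$ be the operator of Lemma~\ref{lem:smooth} for the set $A$, and let $V_u=\log(h_u/Qh_u)$. We bound the time averages of $V_u(X_{t+u})$ and of $\log Qh_u(X_{t+u})$ separately.

\smallskip
\emph{The average of $V_u$.} For a trajectory $\omega$ on $[0,s]$, let $\Phi(\omega)=s^{-1}\int_0^sV_u(\omega_u)\,du$. By \eqref{eq:Q1}, the operator $\cL+V_u/a$ is nonpositive for each $u$. The Feynman--Kac bound \cite[Appendix~1, Lemma~7.2]{KL} gives $\E e^{s\Phi(Y)/a}\le1$, so
\begin{equation}\label{eq:FK}
\P(\Phi(Y)>m/10)\le e^{-30m}\,.
\end{equation}

We transfer this bound to $X$ by means of the hypothesis. Let $F_u=\delta^{-1}(I+Q)(P_{s-u}^{A,+}g+P_{s-u}^{A,-}g')$. The logarithm is $\delta^{-1}$-Lipschitz on $[\delta,\infty)$. So $F_u$ and $F_u+V_u$ are increasing. They are bounded by $5e^{2m}$ and depend on a box of radius $3\kappa mL$. Hence $(\Phi-m/10)_+=G-G'$, where
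\[G'(\omega)=\frac1s\int_0^sF_u(\omega_u)\,du\,,\qquad G=\max\{G'+\Phi-m/10,\ G'\}\]
are increasing functions of the trajectory, bounded by $6e^{2m}$.

Let $B$ be the concentric box of radius $10\kappa mL$. Write $\E_x^{B,\pm}$ for the expectation of the chain in $B$ with boundary $\pm$ started from $x$, and define
\[D_0(x)=\frac{\E_x^{B,+}G-\E_x^{B,-}G'}{6e^{2m}}\ \ge\ \frac{\E_x(\Phi-m/10)_+}{6e^{2m}}\,.\]
Then $D_0\in\cD_{10m}$. Applying \eqref{eq:loc} to $F_u$ and $F_u+V_u$, the difference between the two sides has $\pi$-mean at most $3e^{-40m}$. With \eqref{eq:FK} this gives $\pi(D_0)\le e^{-20m}$. By $\mathsf H(10m,t,\eta)$, we have $D_0(X_t)\le2e^{-10m}$ except with probability $\eta$. Markov's inequality then yields
\begin{equation}\label{eq:fine}
\P\Big(\frac1s\int_0^sV_u(X_{t+u})\,du>\frac m{10}+1\Big)\le\eta+e^{-m}\,.
\end{equation}

\smallskip
\emph{The average of $\log Qh_u$.} By \eqref{eq:Q2},
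\[\log Qh_u(X_{t+u})\le\log Qh_u(Y_{t+u})+\big[U_A(X^+_{t+u})-U_A(X^-_{t+u})\big]+1\,.\]
Since $\pi(Qh_u)\le2\delta$, the inequalities of Jensen and Markov show that the time average of the first term is at most $\log(2\delta)+m/10$, except with probability $e^{-m/10}$. The bracket never exceeds $K^3$. By Claim~\ref{cl:total} and Markov's inequality, its time average is at most $m/10+1$, except with probability $K^{-27}$.

\smallskip
Combine these bounds with \eqref{eq:fine}. Except with probability $\eta+K^{-26}$, there is a time $u\le s$ with $h_u(X_{t+u})\le\delta e^{m/2}$. At that time the nonnegative martingale $P_{s-u}D(X_{t+u})$ is also at most $\delta e^{m/2}$. By optional stopping, the probability that it reaches this level and ends above $\delta e^m$ is at most $e^{-m/2}$. Its final value is $D(X_{t+s})$, and $\delta e^m=e^m\pi(D)+e^{-m}$. The claim follows.
\end{proof}

By \eqref{eq:ultra}, the density of $X_{t_0}$ is at most $e^{CK^2}$. Choose an integer $j\le C\Theta$ with $m=10^j\Theta^{12}\ge2CK^2$. Markov's inequality gives $\mathsf H(m,t_0,e^{-m/2})$. Now apply Claim~\ref{cl:step} $j$ times. This takes a total time $300aj\le\tau$. So $\mathsf H(\Theta^{12},t,K^{-24})$ holds for all $t\ge t_0+\tau$.

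Finally, let $g$, $A$ and $B$ be as in the proposition. Put $m=\Theta^{12}$ and $B_0=A^{+\kappa mL/2}\subset B$. The function $D=P_s^{B_0,+}g-P_s^{B_0,-}g$ belongs to $\cD_m$, is at most $1$, and dominates $P_s^{B,+}g-P_s^{B,-}g$. By \eqref{eq:loc}, $\pi(D)\le e^{-4m}$. Therefore $\E D(X_t)\le2e^{-m}+K^{-24}\le K^{-23}$. \qed

\end{document}
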